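\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\af}{\mathfrak a}
\newcommand{\gf}{\mathfrak g}
\newcommand{\kf}{\mathfrak k}
\newcommand{\pf}{\mathfrak p}
\newcommand{\nf}{\mathfrak n}
\newcommand{\zf}{\mathfrak z}
\newcommand{\Sie}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
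\newcommand{\cW}{\mathcal W}
\newcommand{\bs}{\backslash}
\newcommand{\wX}{\widetilde X}
\newcommand{\Trreg}{\operatorname{Tr}_{\mathrm{reg}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Approximation of $L^2$-torsion]
{A short proof of the approximation of $L^2$-torsion for arithmetic locally symmetric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matz and M\"uller showed that the regularized analytic torsion of congruence quotients of a symmetric space, taken with strongly acyclic coefficients, approximates the $L^2$-torsion. Their theorem concerns reductive groups with the properties (TWN) and (BD), and levels supported at a fixed finite set of primes. We give a short proof which needs none of these three restrictions. It uses neither the spectral side of the trace formula nor weighted orbital integrals. The main step is an elementary estimate, uniform in the level, which compares Arthur's distribution with integrals of the kernel over compact sets.
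\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to give a short proof of the main theorem of Matz and M\"uller \cite{MM23}, which determines the growth of the analytic torsion along sequences of arithmetic locally symmetric manifolds of finite volume. Such limit formulas are the analytic half of the method by which Bergeron and Venkatesh \cite{BV} produce torsion in the cohomology of arithmetic groups. We also reprove the two results of \cite{MM23} on which the definition of the torsion depends. The argument applies to all reductive groups and settles Conjecture~1.4 of that paper.

\subsection{Analytic torsion}
For a flat Hermitian vector bundle over a closed Riemannian manifold $X$, let $\zeta_p(s)$ be the zeta function of the Laplacian on $p$-forms. The torsion of Ray and Singer \cite{RS} is given by $\log T_X=\frac12\sum_p(-1)^pp\,\zeta_p'(0)$. Now let $X_j$ be compact quotients of a symmetric space $\wX$ of non-compact type whose injectivity radii tend to infinity, and let the bundles come from a strongly acyclic representation $\tau$. By \cite[Theorem 4.5]{BV}, the quotient $\log T_{X_j}(\tau)/\vol(X_j)$ tends to $t^{(2)}_{\wX}(\tau)$, the density of the logarithm of the $L^2$-torsion \cite{Lo}, \cite{Mat}. On a non-compact quotient the heat operator has no trace, and a substitute is needed.

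\subsection{The regularized trace of the heat operator}
We use the setting of \cite{MM17}, \cite{MM23}. Let $G$ be a connected reductive group over $\Q$, of semisimple $\Q$-rank $r$. Put $G_\infty=G(\R)\cap G(\A)^1$. Let $\K_\infty$ be a maximal compact subgroup of $G_\infty$, with Cartan involution $\theta$, and put $\wX=G_\infty/\K_\infty$ and $d=\dim\wX$. For an open compact subgroup $K\subset G(\A_f)$, the space
\[
X(K)=G(\Q)\bs G(\A)^1/\K_\infty K
\]
is a finite union of quotients $\Gamma_x\bs\wX$, where $\Gamma_x=G(\Q)\cap xKx^{-1}$, $x\in G(\A_f)$. We call $K$ \emph{neat} if, for every element of every $\Gamma_x$, the eigenvalues in a faithful representation generate a torsion free group.

Two kinds of Laplacians will occur. The first is the Bochner-Laplace operator $\Delta_\nu$ attached to a finite dimensional unitary representation $\nu$ of $\K_\infty$. The second is the Hodge Laplacian $\Delta_p(\tau)$ on $p$-forms with values in the flat bundle attached to an irreducible finite dimensional representation $\tau$ of $G_\infty$. As usual, $\tau$ carries an admissible inner product \cite{MaMu}. If $\Delta$ is one of these operators, its heat operator on $\wX$ is convolution with a matrix valued function $\cH_t$ on $G_\infty$. Put $h_t=\tr\cH_t$ and
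\begin{equation}\label{regtrace}
\Trreg(e^{-t\Delta})=\vol(K)^{-1}J(h_t\otimes\one_K),
\end{equation}
where $J$ is the geometric side of Arthur's non-invariant trace formula. For small $t$ we recover \cite[Theorem 1.1]{MM23}.

\begin{theo}\label{thm-small}
If $K$ is neat, then as $t\searrow0$ there is an asymptotic expansion
\begin{equation}\label{expansion}
\Trreg(e^{-t\Delta})\sim t^{-d/2}\sum_{j\ge0}a_jt^j+t^{-(d-1)/2}\sum_{j\ge0}\sum_{i=0}^r b_{ij}\,t^{j/2}(\log t)^i .
\end{equation}
\end{theo}

Put $\tau_\theta=\tau\circ\theta$. The condition $\tau\not\cong\tau_\theta$ will always refer to the representations of the Lie algebra.\footnote{This matters only if $G_\infty$ is disconnected, and then it is the necessary reading. The standard representation of $\GL(2,\R)^1$ differs from its twist by the sign of the determinant, but cusp forms of weight $3$ give harmonic $1$-forms, and the integral \eqref{zeta} diverges.} For large $t$ we obtain the following uniform version of \cite[Theorem 1.2]{MM23}.

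\begin{theo}\label{thm-large}
Assume that $\tau\not\cong\tau_\theta$, and fix an open compact subgroup $\K_0\subset G(\A_f)$. There are $C,c>0$ such that
\[
\bigl|\Trreg(e^{-t\Delta_p(\tau)})\bigr|\le C\vol(X(K))\,e^{-ct}
\]
for all $t\ge1$, all $p$, and all neat open subgroups $K\subset\K_0$.
\end{theo}

\subsection{Regularized analytic torsion}
Let $\tau\not\cong\tau_\theta$ and let $K$ be neat. The two theorems show that
\begin{equation}\label{zeta}
\zeta_p(s;\tau)=\frac1{\Gamma(s)}\int_0^\infty\Trreg(e^{-t\Delta_p(\tau)})\,t^{s-1}\,dt,\qquad\Re(s)>d/2,
\end{equation}
continues meromorphically to $\C$. Writing $\FP_{s=0}$ for the constant Laurent coefficient at $0$, one sets
\[
\log T_{X(K)}(\tau)=\frac12\sum_{p=0}^d(-1)^pp\,\FP_{s=0}\frac{\zeta_p(s;\tau)}{s}.
\]
The constant $t^{(2)}_{\wX}(\tau)$ is given by the same formulas with $h_t(1)$ in place of the regularized trace. In that case the zeta functions are holomorphic at $0$, and the finite parts are their derivatives.

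\subsection{Approximation of $L^2$-torsion}
We can now state the limit formula.

\begin{theo}\label{thm-main}
Let $G$ be a connected reductive group over $\Q$, and assume that $\tau\not\cong\tau_\theta$. Let $\{K_j\}$ be a sequence of neat open subgroups of an open compact subgroup $\K_0\subset G(\A_f)$. Suppose that
\begin{equation}\label{cond}
\lim_{j\to\infty}\one_{K_j}(x^{-1}\gamma x)=0\qquad\text{for all }x\in G(\A_f),\ \gamma\in G(\Q)\setminus\{1\}.
\end{equation}
Then
\begin{equation}\label{limit}
\lim_{j\to\infty}\frac{\log T_{X(K_j)}(\tau)}{\vol(X(K_j))}=t^{(2)}_{\wX}(\tau).
\end{equation}
\end{theo}

Following \cite{MM23}, write $K_j\to1$ if each neighborhood of $1$ in $G(\A_f)$ contains almost all $K_j$. For a finite non-empty set $S$ of primes, write $K_j\to_S1$ if $K_j=K_{S,j}\times K^S$, where $K^S$ is fixed and the groups $K_{S,j}$ shrink to $1$ in $\prod_{q\in S}G(\Q_q)$ in the same sense.

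\begin{cor}\label{cor-main}
For every connected reductive group $G$ over $\Q$ and every $\tau\not\cong\tau_\theta$, the formula \eqref{limit} holds if $K_j\to_S1$ or if $K_j\to1$.
\end{cor}

For groups with the properties (TWN) and (BD) of \cite{FLM15}, the first case is the main theorem \cite[Theorem 1.5]{MM23}. The second case is \cite[Conjecture 1.4]{MM23}. Earlier results cover hyperbolic manifolds \cite{MP}, \cite{Ra} and principal congruence subgroups of $\GL(n)$ and $\SL(n)$ \cite{MM20}. Berland \cite{Be25}, \cite{Be26} has refined the method of Matz and M\"uller to obtain a rate of convergence for principal congruence subgroups and coefficients with a large spectral gap. For general groups he assumes (TWN), (BD), and either a fixed set of primes or a conjectural bound for Arthur's global coefficients. We do not obtain a rate. Property (BD) has recently been proved for all groups in \cite{GLMS}, where (TWN) remains a hypothesis.

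\subsection{Method of proof}
In \cite{MM23} large times are treated by the refined spectral expansion, with bounds for intertwining operators and for the discrete spectra of Levi subgroups. Small times are treated by the fine geometric expansion and an analysis of the weights in unipotent orbital integrals. We use neither expansion.

The number $J(f)$ is a value of a polynomial $J^T(f)$, and for large $T$ this polynomial is close to the integral of the kernel of $f$ over a compact part of $G(\Q)\bs G(\A)^1$. Our main observation is that for $f=h\otimes\one_K$ the error is bounded \emph{independently of $K\subset\K_0$}. The reason is that the inequality
\begin{equation}\label{riemann}
\Bigl|\sum_{s\in w\Z}\phi(s)-\frac1w\int_\R\phi(s)\,ds\Bigr|\le\int_\R|\phi'(s)|\,ds
\end{equation}
holds for every mesh $w>0$. Polynomial extrapolation then expresses $J(f)$ through integrals over compact sets. There the heat kernel is non-negative on the diagonal and decays pointwise because of the spectral gap, which gives Theorem~\ref{thm-large}. For fixed $t$, the limit in $j$ follows by dominated convergence. Finally, near the identity the distributions $h\mapsto J(h\otimes\one_K)$ all lie in one finite dimensional space which is stable under dilations. This gives Theorem~\ref{thm-small}, and it allows the limit in $j$ to be interchanged with the finite part.

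Several of the ideas are borrowed. The combination of a spectral gap with dominated convergence is that of \cite{BV}, and a comparison with the time $t=1$ is used for hyperbolic manifolds in \cite{MP}. Approximating $J^T$ by truncated integrals and extrapolating goes back to Arthur \cite{Ar85}. It was developed in \cite{FLM15}, \cite{FL16}, \cite{FL18}, with truncation errors that grow with the level. Lemmas~\ref{lem-count} and~\ref{lem-const} are variants of the classical estimates for kernels and constant terms in \cite[\S I.2]{MW}; see \cite{BCZ} for a related use of constant terms in truncation. Homogeneity of invariant distributions on the nilpotent cone goes back to Harish-Chandra (see \cite{BaV}), and homogeneity of nilpotent terms in a trace formula is studied in \cite{Ch}. The induction in Proposition~\ref{prop-finite} is modeled on the one in \cite{Ar85}. The use of neatness and of a rescaled parametrix in Section~\ref{sec-small} follows \cite{MM17}, \cite{MM23}. No result of \cite{MM23} is assumed.

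Section~\ref{sec-prelim} states the facts that we quote. Section~\ref{sec-trunc} contains the uniform estimate, and Section~\ref{sec-nil} the finite dimensionality. Theorems~\ref{thm-small}, \ref{thm-large} and~\ref{thm-main} are proved in Sections~\ref{sec-small}, \ref{sec-large} and~\ref{sec-approx}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}
Let $\gf=\kf\oplus\pf$ be the Cartan decomposition of $\Lie G_\infty$. Fix a symmetric form $B$ on $\gf$, invariant under $G_\infty$ and $\theta$, which is positive on $\pf$ and negative on $\kf$. It defines the metric of $\wX$, the Casimir element $\Omega$, and the norm $\|Y\|^2=-B(Y,\theta Y)$. Let $\rho(g)$ be the distance from $\K_\infty$ to $g\K_\infty$ in $\wX$.

Fix an embedding of $G$ in a special linear group over $\Q$. Eigenvalues, characteristic polynomials and the operator norm $\|g\|\ge1$ refer to this embedding. We have $\log\|g\|\ll1+\rho(g)$, and for large $m$ the function $\|g\|^{-m}$ is integrable over $G_\infty$ and over the unipotent radicals of its parabolic subgroups. Put
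\[
|h|_{k,m}=\sup_{g\in G_\infty}\|g\|^m\sum_D|Dh(g)|,
\]
where $D$ runs over a basis of the left invariant differential operators of order at most $k$. Let $\cS(G_\infty)$ be the space of smooth functions for which all these norms are finite. The function $h\otimes\one_K$ on $G(\A)^1$ equals $h(g_\infty)$ on $G_\infty\times K$ and vanishes elsewhere.

We give $\K_\infty$ volume $1$ and $\wX$ its Riemannian measure. For neat $K$ we then have $\vol(X(K))=v_G/\vol(K)$, where $v_G=\vol(G(\Q)\bs G(\A)^1)$. For arbitrary $K$ put $J_K(h)=v_G^{-1}J(h\otimes\one_K)$. In the neat case \eqref{regtrace} becomes
\begin{equation}\label{normalized}
\Trreg(e^{-t\Delta})=\vol(X(K))\,J_K(h_t).
\end{equation}

Fix a minimal parabolic $\Q$-subgroup $P_0=M_0N_0$ and a maximal compact subgroup $\K=\K_\infty\K_f$ of $G(\A)$ which is admissible relative to $M_0$. All parabolic subgroups $P=M_PN_P$ below are standard. We write $\delta_P$ for the modulus function, put $\delta_0=\delta_{P_0}$, and give $N_P(\Q)\bs N_P(\A)$ volume $1$. Recall that $N_P(\Q)$ is dense in $N_P(\A_f)$. If $K_P$ denotes the projection of $K\cap P(\A_f)$ to $M_P(\A_f)$, then
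\begin{equation}\label{finite-const}
\int_{N_P(\A_f)}\one_K(ln)\,dn=\vol(K\cap N_P(\A_f))\,\one_{K_P}(l),\qquad l\in M_P(\A_f).
\end{equation}

Let $A=\exp\af$ be the identity component of the intersection of $G_\infty$ with the maximal $\Q$-split torus of $M_0$, so that $\dim\af=r$. Let $H_0\colon G(\A)^1\to\af$ be the Iwasawa projection and $\Pi^P$ the set of simple roots of $M_P$. For $P_1\subset P_2$ there is the usual decomposition
\begin{equation}\label{decomp}
\af=\af_0^{P_1}\oplus\af_{P_1}^{P_2}\oplus\af_{P_2}^G,\qquad X=X_0+X_1+X_2 .
\end{equation}

\subsection{Arthur's distribution}
A general reference is \cite[\S\S6--9]{Ar05}. Choose a compact set $\omega\subset N_0(\A)M_0(\A)^1$ and $0<c_0<1$ such that the Siegel sets
\[
\Sie^P=\{pak: p\in\omega,\ a\in A,\ k\in\K,\ a^\beta>c_0\text{ for all }\beta\in\Pi^P\}
\]
satisfy $P(\Q)\Sie^P=G(\A)^1$. In these coordinates the Haar measure is $\delta_0(a)^{-1}dp\,da\,dk$. For $T\in\af$, let $\Sie^P(T)\subset\Sie^P$ be the subset where the projection of $T-\log a$ to $\af_0^P$ is a non-negative combination of the coroots $\beta^\vee$, $\beta\in\Pi^P$. On $\Sie^P(T)$ this projection has norm $O(1+\|T\|)$. Let $F^P(\cdot,T)$ be the characteristic function of $P(\Q)\Sie^P(T)$.

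For $f=h\otimes\one_K$ with $h\in\cS(G_\infty)$ put
\[
k_P(x)=\sum_{\mu\in M_P(\Q)}\int_{N_P(\A)}f(x^{-1}\mu nx)\,dn,\qquad
k_{P_1,P_2}=\sum_{P_1\subset P\subset P_2}(-1)^{\dim\af_P^G}k_P .
\]
Call $T$ \emph{regular} if $\alpha(T)>d_0$ for all $\alpha\in\Pi^G$, where $d_0$ is a large constant independent of $f$. For regular $T$, Arthur's modified kernel is \cite[\S\S6--7]{Ar78}
\begin{equation}\label{modified}
\begin{split}
k^T(x)={}&F^G(x,T)k_G(x)\\
&+\sum_{P_1\subsetneq P_2}\ \sum_{\gamma\in P_1(\Q)\bs G(\Q)}F^{P_1}(\gamma x,T)\,\sigma_{P_1}^{P_2}(H_0(\gamma x)-T)\,k_{P_1,P_2}(\gamma x).
\end{split}
\end{equation}
Here $\sigma_{P_1}^{P_2}$ is the characteristic function of a subset of $\af$. By \cite[Lemma 6.1, Corollary 6.2]{Ar78}, the elements $X$ of this subset satisfy, in the notation \eqref{decomp},
\begin{equation}\label{sigma}
\alpha(X_1)>0\quad(\alpha\in\Pi^{P_2}\setminus\Pi^{P_1}),\qquad\|X_2\|\ll\|X_1\|.
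\end{equation}
For regular $T$ the integral $J^T(f)$ of $k^T$ over $G(\Q)\bs G(\A)^1$ converges absolutely and is a polynomial in $T$ of degree at most $r$. By definition, $J(f)$ is the value of this polynomial at a certain point $T_0$ independent of $f$. This construction is due to Arthur \cite{Ar78}, \cite{Ar81}. Its extension to test functions without compact support, which \eqref{regtrace} presupposes, is in \cite[\S5]{FL16}.

We also need the behavior of $J$ under conjugation \cite[Theorem 3.2]{Ar81}, \cite[\S9]{Ar05}. For $f\in C_c^\infty(G(\A)^1)$, $y\in G(\A)^1$ and $f^y(x)=f(yxy^{-1})$ one has
\begin{equation}\label{variance}
J(f^y)-J(f)=\sum_{Q\ne G}J^{M_Q}(f_{Q,y}),
\end{equation}
where $J^{M_Q}$ is the distribution for the group $M_Q$, and
\[
f_{Q,y}(l)=\int_\K\int_{N_Q(\A)}f(k^{-1}lnk)\,p_Q(H_0(ky))\,dn\,dk,\qquad l\in M_Q(\A)^1,
\]
with certain polynomials $p_Q$ on $\af$. Their form plays no role.

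\subsection{Heat kernels}
The lift of $\Delta$ to $\wX$ is a Bochner-Laplace operator plus a parallel endomorphism. We use two standard consequences of the parametrix construction; see \cite{Do}, \cite[Theorem 2.30]{BGV} and \cite[\S2]{Mu}. First, for each left invariant differential operator $D$ there are $b,c>0$ with
\begin{equation}\label{gauss}
\|D\cH_t(g)\|\ll t^{-b}e^{-c\rho(g)^2/t},\qquad g\in G_\infty,\ 0<t\le2.
\end{equation}
Second, there are smooth functions $\phi_i$ such that for every $L$, as $t\searrow0$,
\begin{equation}\label{parametrix}
h_t=t^{-d/2}e^{-\rho^2/4t}\sum_{i=0}^Lt^i\phi_i+O(t^{L-d/2-1})
\end{equation}
in the $C^1$-norm on a fixed neighborhood of $1$.

For $t\ge1$ write $\cH_t$ as a convolution $\cH_1*\dots*\cH_1*\cH_{t'}$ with $1\le t'\le2$. Left invariant derivatives fall on the last factor, and $\|g\|$ is submultiplicative. So \eqref{gauss} shows that $h_t\in\cS(G_\infty)$ for all $t>0$, and that for each $m$ there is $b_m>0$ with
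\begin{equation}\label{crude}
|h_t|_{1,m}\ll e^{b_mt},\qquad t\ge1.
\end{equation}

The last input is the spectral gap of Bergeron and Venkatesh.

\begin{lem}\label{lem-gap}
If $\tau\not\cong\tau_\theta$, there is $c_\tau>0$ such that $\Delta_p(\tau)\ge c_\tau$ on $\Gamma\bs\wX$, for all $p$ and all torsion free discrete subgroups $\Gamma\subset G_\infty$.
\end{lem}

\begin{proof}
Let $\tau'$ be an irreducible constituent of $\tau|_\gf$. The constituents are permuted transitively by $\K_\infty$, so $\tau'\not\cong\tau'_\theta$. By Kuga's formula \cite[(6.9)]{MaMu}, it suffices to bound $\tau'(\Omega)-\pi(\Omega)$ from below, where $\pi$ is an irreducible unitary representation of $G_\infty^0$ with $(\pi\otimes\Lambda^p\pf^*\otimes\tau')^\kf\ne0$. This difference is a sum of contributions from the simple ideals of $\gf$ and from the center $\zf$. A simple ideal contributes a non-negative amount. By the proof of \cite[Lemma 4.1]{BV}, the amount is bounded away from $0$, uniformly in $\pi$, unless the corresponding factor of $\tau'$ is $\theta$-invariant. On $\zf\cap\kf$ we have $\pi=-\tau'$, while on $\zf\cap\pf$ the character of $\tau'$ is real and that of $\pi$ is imaginary. So the center contributes at least $\|\tau'|_{\zf\cap\pf}\|^2$. Since $\tau'\not\cong\tau'_\theta$, one of these lower bounds is positive.
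\end{proof}

\section{A truncation estimate which is uniform in the level}\label{sec-trunc}

In this section $f=h\otimes\one_K$, where $h\in\cS(G_\infty)$ and $K$ is an open subgroup of a fixed open compact subgroup $\K_0$. The integer $m$ is sufficiently large. Implied constants may depend on $\K_0$ and $m$, but not on $K$ or $h$.

\subsection{Approximation by constant terms}

\begin{lem}\label{lem-count}
Fix a discrete subgroup $\Gamma^0\subset G_\infty$. For $a\in A$ with $a^\beta>c_0$ for all $\beta\in\Pi^G$, we have
\[
\sum_{\gamma\in\Gamma^0}\|a^{-1}\gamma a\|^{-m}\ll\delta_0(a).
\]
\end{lem}

\begin{proof}
Choose a basis of $\gf$ consisting of eigenvectors for $A$. Let $\cB$ be the exponential of a cube around $0$, so small that the sets $\gamma\cB$ are disjoint. Then $\cB_a=\cB\cap a^{-1}\cB a$ contains the exponential of the box obtained by scaling each side by $\min(1,a^{-\beta})$, where $\beta$ is the weight of that side. Hence $\vol(\cB_a)\gg\delta_0(a)^{-1}$. The sets $a^{-1}\gamma a\cB_a\subset a^{-1}\gamma\cB a$ are disjoint, so the sum is $\ll\vol(\cB_a)^{-1}\int_{G_\infty}\|g\|^{-m}dg$.
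\end{proof}

\begin{lem}\label{lem-const}
Let $x=pak\in\Sie^P$.
\begin{enumerate}
\item If $P=G$, then $\sum_{\gamma\in G(\Q)}|f(x^{-1}\gamma x)|\ll|h|_{0,m}\,\delta_0(a)$.
\item If $Q\subset P$ and $\Pi^P\setminus\Pi^Q=\{\alpha\}$, then $|k_P(x)-k_Q(x)|\ll|h|_{1,m}\,\delta_0(a)\,a^{-\alpha}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: reduction to $x=a$ and $P=G$.}
The functions $k_P$ and $k_Q$ are left $N_P(\A)$-invariant, so we may replace $p$ by its projection to $M_P(\A)$. Then $x=ay$ with $y$ in a fixed compact set. Conjugating $f$ by $y$ changes the norms of $h$ by bounded factors. It replaces $K$ by a subgroup of $y_f\K_0y_f^{-1}$, and only finitely many groups $y_f\K_0y_f^{-1}$ occur. So we may take $x=a$. Now (1) follows from Lemma~\ref{lem-count}.

For $l\in(M_P)_\infty$ put
\[
h_P(l)=\int_{N_P(\R)}h(ln)\,dn=\int_{N_P(\R)}h(nl)\,dn .
\]
The entries of $l$ and $n$ are polynomials in those of $nl$, so $|h_P|_{k,m}\ll|h|_{k,m'}$ for some $m'$. By \eqref{finite-const}, the difference $k_P(a)-k_Q(a)$ equals $\delta_P(a)\vol(K\cap N_P(\A_f))$ times the corresponding difference for the group $M_P$, its parabolic subgroup $Q\cap M_P$, and the function $h_P\otimes\one_{K_P}$. The volume is bounded, $K_P\subset(\K_0)_P$, and $\delta_0=\delta_P\,\delta_{P_0\cap M_P}$ on $A$. So we may take $P=G$.

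Put $N=N_Q$, $\Gamma=G(\Q)\cap K$, $\Gamma^0=G(\Q)\cap\K_0$ and $\Gamma_Q=\Gamma\cap Q$. Then $k_G(a)=\sum_{\gamma\in\Gamma}h(a^{-1}\gamma a)$. Every root $\beta$ of $N$ satisfies
\begin{equation}\label{roots}
a^\beta\gg a^\alpha\gg1 .
\end{equation}

\emph{Step 2: the elements outside $Q$.}
Let $\ell=\dim N$, and let $e$ be a rational generator of the line $\Lambda^\ell\Lie N\subset\Lambda^\ell\Lie G$. The stabilizer of this line is $Q$. Extend $e$ to a rational basis of weight vectors of the $G$-module which it generates. The weight of any other basis vector is the weight of $e$ minus a non-empty sum of roots of $N$. The orbit $\Gamma^0e$ lies in a lattice. So for $\gamma\in\Gamma^0\setminus Q$, the coordinate of $\gamma e$ at one of these other basis vectors is $\gg1$ in absolute value. By \eqref{roots}, the same coordinate of $a^{-1}\gamma ae$ is $\gg a^\alpha$. Hence $a^\alpha\ll\|a^{-1}\gamma a\|^{b}$ for a fixed $b$. Lemma~\ref{lem-count}, with $m-b$ in place of $m$, gives
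\[
\sum_{\gamma\in\Gamma\setminus\Gamma_Q}|h(a^{-1}\gamma a)|\ll|h|_{0,m}\,\delta_0(a)\,a^{-\alpha}.
\]

\emph{Step 3: the elements of $Q$.}
Choose a rational basis $Y_1,\dots,Y_\ell$ of $\Lie N$ consisting of root vectors, whose roots $\beta_1,\dots,\beta_\ell$ have non-increasing height. The first $i$ vectors span the Lie algebra of a normal subgroup $U_i$ of $N(\R)$. Give $U_i=U_{i-1}\exp(\R Y_i)$ the product measure. Let $v_i$ be the covolume of the cocompact lattice $\Gamma_i=\Gamma\cap U_i$ in $U_i$, and put
\[
S_i=\frac1{v_i}\sum_{\gamma\in\Gamma_Q/\Gamma_i}\int_{U_i}h(a^{-1}\gamma na)\,dn,\qquad0\le i\le\ell.
\]
Then $S_0=\sum_{\gamma\in\Gamma_Q}h(a^{-1}\gamma a)$. Moreover $S_\ell=k_Q(a)$. Indeed, since $N(\Q)$ is dense in $N(\A_f)$, an element $\mu\in M_Q(\Q)$ contributes to $k_Q(a)$ only if $\mu N(\Q)$ meets $\Gamma$, and $v_\ell\vol(K\cap N(\A_f))=1$.

The image of $\Gamma_i$ in $U_i/U_{i-1}=\R$ is $w\Z$, where $w=v_i/v_{i-1}$. For each $\gamma\in\Gamma_Q/\Gamma_i$ apply \eqref{riemann} to
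\[
\phi(s)=\int_{U_{i-1}}h\bigl(a^{-1}\gamma n\exp(sY_i)a\bigr)\,dn .
\]
(To prove \eqref{riemann}, compare $\phi(s)$ with the mean of $\phi$ over $[s,s+w]$.) Since $\Ad(a^{-1})Y_i=a^{-\beta_i}Y_i$, we get
\[
|S_{i-1}-S_i|\le\frac{a^{-\beta_i}}{v_{i-1}}\sum_{\gamma\in\Gamma/\Gamma_i}\int_{U_i}|Y_ih|(a^{-1}\gamma na)\,dn .
\]
The right hand side can only increase when $\Gamma$ is replaced by $\Gamma^0$, because $v_{i-1}$ can only decrease and $\Gamma/\Gamma_i$ injects into $\Gamma^0/\Gamma^0_i$. This removes the dependence on $K$. If $C_i$ is a bounded fundamental domain for $\Gamma_i^0\bs U_i$, we obtain
\[
|S_{i-1}-S_i|\ll a^{-\alpha}\int_{C_i}\sum_{\gamma\in\Gamma^0}|Y_ih|(a^{-1}\gamma a\cdot a^{-1}na)\,dn\ll|h|_{1,m}\,\delta_0(a)\,a^{-\alpha}.
\]
The last inequality follows from Lemma~\ref{lem-count}, as $a^{-1}C_ia$ stays bounded by \eqref{roots}. Summing over $i$ and adding Step~2 proves (2).
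\end{proof}

\subsection{Comparison with integrals over compact sets}
Let $\xi\in\af$ satisfy $\alpha(\xi)=1$ for all $\alpha\in\Pi^G$, and put $T(R)=T_0+R\xi$. Fix $R_0\ge1$ such that $T(R)$ is regular for $R\ge R_0$. Define
\[
W_R(x)=\sum_{i=1}^{r+1}(-1)^{i-1}\binom{r+1}{i}F^G(x,T(iR)).
\]
The coefficients add up to $1$. So the compactly supported functions $W_R$ on $G(\Q)\bs G(\A)^1$ are uniformly bounded and tend pointwise to $1$ as $R\to\infty$.

\begin{prop}\label{prop-key}
For all $R\ge R_0$, all open subgroups $K\subset\K_0$ and all $h\in\cS(G_\infty)$,
\begin{gather}
\Bigl|J(f)-\int_{G(\Q)\bs G(\A)^1}W_R(x)k_G(x)\,dx\Bigr|\ll e^{-R/2}|h|_{1,m},\label{key1}\\
\int_{G(\Q)\bs G(\A)^1}|W_R(x)|\sum_{\gamma\in G(\Q)}|f(x^{-1}\gamma x)|\,dx\ll R^r|h|_{0,m}.\label{key2}
\end{gather}
\end{prop}

\begin{proof}
Integrating Lemma~\ref{lem-const}(1) over the sets $\Sie^G(T(iR))$ gives \eqref{key2}.

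Let $T=T(R)$. By \eqref{modified}, the difference between $J^T(f)$ and $\int F^G(x,T)k_G(x)\,dx$ is at most
\begin{equation}\label{error}
\sum_{P_1\subsetneq P_2}\int_{\Sie^{P_1}(T)}\sigma_{P_1}^{P_2}(H_0(x)-T)\,|k_{P_1,P_2}(x)|\,dx
\end{equation}
in absolute value. Let $x=pak$ be a point where the integrand is non-zero, and decompose $X=\log a-T$ as in \eqref{decomp}. Let $\alpha\in\Pi^{P_2}\setminus\Pi^{P_1}$. Then $\alpha(X_2)=0$. Also $\alpha(X_0)\ge0$, because $-X_0$ is a non-negative combination of simple coroots other than $\alpha^\vee$. By \eqref{sigma},
\[
\alpha(\log a)\ge\alpha(T)+\alpha(X_1)>0 .
\]
In particular $x\in\Sie^P$ for all $P\subset P_2$. Now choose $\alpha$ so that $\alpha(X_1)$ is maximal. Then $\alpha(X_1)\ge c\|X_1\|$ for a fixed $c>0$. Group the terms of $k_{P_1,P_2}$ into pairs $\pm(k_P-k_Q)$ with $\Pi^P=\Pi^Q\sqcup\{\alpha\}$. Lemma~\ref{lem-const}(2) yields
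\[
\delta_0(a)^{-1}|k_{P_1,P_2}(x)|\ll|h|_{1,m}\,e^{-R-c\|X_1\|}.
\]
Since $\|X_0\|\ll R$ and $\|X_2\|\ll\|X_1\|$, the sum \eqref{error} is $\ll R^re^{-R}|h|_{1,m}\ll e^{-R/2}|h|_{1,m}$.

The polynomial $R\mapsto J^{T(R)}(f)$ has degree at most $r$, so its differences of order $r+1$ vanish. Thus
\[
J(f)=J^{T(0)}(f)=\sum_{i=1}^{r+1}(-1)^{i-1}\binom{r+1}{i}J^{T(iR)}(f).
\]
Applying the preceding estimate to each term gives \eqref{key1}.
\end{proof}

\section{Distributions on the nilpotent cone}\label{sec-nil}

In this section $K$ is an arbitrary open compact subgroup of $G(\A_f)$.

\subsection{Passage to the Lie algebra}

\begin{lem}\label{lem-supp}
The value $J_K(h)$ depends only on the values of $h$ at those $g\in G_\infty$ which have the same characteristic polynomial as an element of some $\Gamma_x$. These polynomials have integer coefficients.
\end{lem}

\begin{proof}
In $k_P(x)$ the function $h$ is evaluated at $g=x_\infty^{-1}\mu n_\infty x_\infty$, subject to $\mu n_f\in x_fKx_f^{-1}$. By density there is then $n'\in N_P(\Q)$ with $\mu n'\in\Gamma_{x_f}$. The elements $g$, $\mu$ and $\mu n'$ have the same characteristic polynomial. It is integral because $\mu n'$ is rational and lies in a compact subgroup of $G(\A_f)$.
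\end{proof}

Let $\cN\subset\gf$ be the cone of nilpotent elements. Let $\gf_\epsilon\supset\cN$ be the invariant open set of elements whose eigenvalues have modulus less than $\epsilon$. For $0<\epsilon<1$, the exponential maps $\gf_\epsilon$ diffeomorphically onto an open subset of $G_\infty$. Fix $\epsilon$ so small that, for $Y\in\gf_\epsilon$, the coefficients of the characteristic polynomials of $e^Y$ and of $1$ differ by less than $1$. Then the characteristic polynomial of $e^Y$ is integral only if $Y\in\cN$. By Lemma~\ref{lem-supp},
\[
u_K(\psi)=J_K(\psi\circ\log),\qquad\psi\in C_c^\infty(\gf_\epsilon),
\]
defines a distribution supported on $\cN$. We extend it by zero to $\gf$.

Call a distribution $u$ on $\gf$ \emph{mild} if $u(\psi_i)\to0$ whenever the test functions $\psi_i$ are supported in a fixed compact set, are bounded in $C^1$, and tend to $0$ uniformly. A mild distribution has order at most $1$. Proposition~\ref{prop-key} gives
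\begin{equation}\label{bound}
|J_K(h)|\ll R^r|h|_{0,m}+e^{-R/2}|h|_{1,m},\qquad R\ge R_0 .
\end{equation}
Since $R$ may be taken arbitrarily large, $u_K$ is mild.

\subsection{Dilations}
For $\lambda>0$ put $(D_\lambda u)(\psi)=u(\psi(\lambda^{-1}\,\cdot))$. These operators preserve mildness, invariance under $G_\infty$, and the property of being supported on $\cN$. Let $\cI$ be the space of distributions with all three properties, and let $\ev_0\in\cI$ be evaluation at $0$.

\begin{lem}\label{lem-inv}
The space $\cI$ has a finite basis consisting of $\ev_0$ and of distributions $u$ which satisfy $D_\lambda u=\lambda^ku$ for integers $k\ge1$.
\end{lem}

\begin{proof}
We use the following standard facts \cite{CoMc}. The cone $\cN$ is a finite union of $G_\infty$-orbits, each stable under dilations. Each orbit carries the invariant symplectic form $([Z,Y],[Z',Y])\mapsto B(Y,[Z,Z'])$. The union $\cN_k$ of the orbits of dimension at most $2k$ is closed, and the orbits of dimension $2k$ are closed submanifolds of $\gf\setminus\cN_{k-1}$.

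Let $\cI_k\subset\cI$ consist of the distributions supported on $\cN_k$, and let $u\in\cI_k$. Suppose that $\psi\in C_c^\infty(\gf\setminus\cN_{k-1})$ vanishes on $\cO=\cN_k\setminus\cN_{k-1}$. Choose cutoff functions $\chi_i$ which equal $1$ near $\cO$, vanish at distance more than $1/i$ from $\cO$, and have gradient $O(i)$. By mildness, $u(\psi)=u(\chi_i\psi)\to0$. Hence the restriction of $u$ to $\gf\setminus\cN_{k-1}$ is a distribution on the manifold $\cO$. Being invariant, it is a linear combination of the symplectic volumes of the orbits in $\cO$. Dilation by $\lambda$ multiplies the symplectic forms by $\lambda$. Therefore $\cI_k/\cI_{k-1}$ is finite dimensional and $D_\lambda$ acts on it as $\lambda^k$. These characters are distinct, so the filtration splits. Finally, $\cI_0=\C\ev_0$.
\end{proof}

Let $\cV_G$ be the span of $\ev_0$ and of the distributions $D_\lambda u_K$, for all $\lambda>0$ and all $K$.

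\begin{prop}\label{prop-finite}
The space $\cV_G$ is finite dimensional. On it $D_\lambda=\lambda^E$, where the endomorphism $E$ has non-negative integer eigenvalues and Jordan blocks of size at most $r+1$. The generalized kernel of $E$ is $\C\ev_0$.
\end{prop}

\begin{proof}
We use induction on $r$. Let $\cW=\bigoplus_{Q\ne G}\cV_{M_Q}$, and let $\lambda$ act on the summand indexed by $Q$ as $\lambda^{\dim N_Q}D_\lambda$. If $r=0$, then $\cW=0$. Otherwise, by induction, $\cW$ is finite dimensional, and the generator of this action has positive integer eigenvalues and Jordan blocks of size at most $r$.

For $y\in G_\infty$ and $\psi\in C_c^\infty(\gf)$ define a test function on $\Lie(M_Q)_\infty$ by
\[
\psi_{Q,y}(Y)=\int_{\K_\infty}\int_{\nf_Q}\psi\bigl(\Ad(k^{-1})(Y+Z)\bigr)\,p_Q(H_0(ky))\,dZ\,dk,
\]
where $\nf_Q=\Lie N_Q(\R)$. To $u\in\cV_G$ and to $w=(w_Q)\in\cW$ we attach the functions of $(y,\psi)$ given by
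\[
(\partial u)(y,\psi)=u(\psi\circ\Ad y)-u(\psi),\qquad(\iota w)(y,\psi)=\sum_{Q\ne G}w_Q(\psi_{Q,y}).
\]
The linear maps $\partial$ and $\iota$ commute with dilations, which act on such functions through the variable $\psi$.

We claim that $\partial u_K\in\iota(\cW)$. All distributions involved are supported on nilpotent elements, so it suffices to test with $\psi\in C_c^\infty(\gf_\epsilon)$. Apply \eqref{variance} to $f=h\otimes\one_K$ with $h=\psi\circ\log$. By \eqref{finite-const}, applied to the finitely many $\K_f$-conjugates of $K$, the function $f_{Q,y}$ is a linear combination of functions $h_{Q,y}\otimes\one_{K'}$. The open compact subgroups $K'\subset M_Q(\A_f)$ and the coefficients do not depend on $(y,\psi)$, and
\[
h_{Q,y}(l)=\int_{\K_\infty}\int_{N_Q(\R)}h(k^{-1}lnk)\,p_Q(H_0(ky))\,dn\,dk .
\]
Let $l$ have integral characteristic polynomial. If $l$ is not unipotent, then $h_{Q,y}$ and $\psi_{Q,y}\circ\log$ both vanish at $l$. If $l=e^Y$ with $Y$ nilpotent, they agree at $l$, because $Z\mapsto e^{-Y}e^{Y+Z}$ is a measure preserving diffeomorphism from $\nf_Q$ to $N_Q(\R)$. By Lemma~\ref{lem-supp} for $M_Q$, we may therefore replace $h_{Q,y}$ by $\psi_{Q,y}\circ\log$. This proves the claim.

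It follows that $\partial(\cV_G)\subset\iota(\cW)$. The kernel of $\partial$ is $\cV_G\cap\cI$. So, as a representation of $\R_{>0}$, the space $\cV_G$ has a subrepresentation contained in $\cI$ whose quotient is a subquotient of $\cW$. Lemma~\ref{lem-inv} now gives all assertions.
\end{proof}

Every $u\in\cV_G$ is tempered. To see this, take a dyadic partition of unity $1=\chi_0(Y)+\sum_{i\ge1}\chi(2^{-i}Y)$, where $\chi$ is supported in an annulus. Since $\cV_G$ is a finite dimensional space of distributions of order at most $1$,
\[
\bigl|u\bigl(\chi(2^{-i}\cdot)\psi\bigr)\bigr|=\bigl|(2^{iE}u)\bigl(\chi\,\psi(2^i\cdot)\bigr)\bigr|\ll2^{i\|E\|}\,\|\chi\,\psi(2^i\cdot)\|_{C^1}.
\]
The sum over $i$ is bounded by a Schwartz seminorm of $\psi$.

\section{Asymptotic expansion of the regularized trace}\label{sec-small}

For $Y=Y_\kf+Y_\pf\in\gf$ write $e^Y\in e^{Y'}\K_\infty$ with $Y'\in\pf$. The smooth map $Y\mapsto Y'$ vanishes on $\kf$, and its differential at $0$ is the projection to $\pf$. Hence $Y'=Y_\pf+O(\|Y\|\,\|Y_\pf\|)$ near $0$. Put $q(Y)=\rho(e^Y)^2=\|Y'\|^2$. Fix $\kappa\in C_c^\infty(\gf_\epsilon)$, equal to $1$ near $0$, with support so small that \eqref{parametrix} holds on its exponential and
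\begin{equation}\label{lower}
q(Y)\ge\tfrac14\|Y_\pf\|^2,\qquad Y\in\supp\kappa .
\end{equation}
Put $\psi_t(Y)=\kappa(Y)h_t(e^Y)$.

\begin{lem}\label{lem-local}
Fix $\K_0$. There is $c>0$ such that $|J_K(h_t)-u_K(\psi_t)|\ll e^{-c/t}$, uniformly for $0<t\le1$ and for neat open subgroups $K\subset\K_0$.
\end{lem}

\begin{proof}
Let $\mathcal Z\subset G_\infty$ be the set of elements whose characteristic polynomial is integral and vanishes at no root of unity other than $1$. This set is closed. By Lemma~\ref{lem-supp} and neatness, $J_K(h)$ depends only on $h|_{\mathcal Z}$. Elements of $\K_\infty$ are semisimple with eigenvalues of modulus $1$, so $\mathcal Z\cap\K_\infty=\{1\}$ by Kronecker's theorem. Hence the closed set $\mathcal Z\cap\supp(1-\kappa\circ\log)$ is disjoint from $\K_\infty$. Choose $\eta_0\in C_c^\infty(G_\infty)$ which vanishes on this set and equals $1$ near $\K_\infty$, and put $\eta=(1-\eta_0)(1-\kappa\circ\log)$. Then $\eta+\kappa\circ\log=1$ on $\mathcal Z$, so
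\[
J_K(h_t)-u_K(\psi_t)=J_K(\eta h_t).
\]
On the support of $\eta$ the function $\rho$ is bounded away from $0$. Thus $|\eta h_t|_{1,m}\ll e^{-c/t}$ by \eqref{gauss}. Now apply \eqref{bound} with $R=R_0$.
\end{proof}

\begin{prop}\label{prop-exp}
For every $u\in\cV_G$, the function $u(\psi_t)$ has an asymptotic expansion of the form \eqref{expansion} as $t\searrow0$.
\end{prop}

\begin{proof}
For $u=\ev_0$ we have $u(\psi_t)=h_t(1)$, and \eqref{parametrix} gives a series like the first one in \eqref{expansion}. By Proposition~\ref{prop-finite} we may therefore assume that
\begin{equation}\label{jordan}
D_\lambda u=\sum_{k\ge1}\sum_{i=0}^r\lambda^k(\log\lambda)^i\,u_{ki},
\end{equation}
a finite sum with $u_{ki}\in\cV_G$. As $u$ has order at most $1$, we may insert \eqref{parametrix}. Put $\lambda=\sqrt t$. It remains to expand $u(\varphi e^{-q/4t})$ in the functions $\lambda^k(\log\lambda)^i$ with $k\ge1$ and $i\le r$, for a fixed smooth function $\varphi$ supported in $\supp\kappa$.

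The quadratic form $B(Y,Y)=\|Y_\pf\|^2-\|Y_\kf\|^2$ vanishes on $\cN$. Choose $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Since $D_\lambda u$ is supported on $\cN$,
\[
u(\varphi e^{-q/4t})=(D_\lambda u)(\Phi_\lambda),\qquad
\Phi_\lambda(Y)=\chi(B(Y,Y))\,\varphi(\lambda Y)\,e^{-q(\lambda Y)/4\lambda^2}.
\]
In linear coordinates, $q(\lambda Y)/\lambda^2=\sum_{j,k}q_{jk}(\lambda Y)Y_jY_k$ with smooth functions $q_{jk}$. So $\Phi_\lambda(Y)$ is smooth on $[0,1]\times\gf$. On its support, \eqref{lower} gives
\[
q(\lambda Y)/\lambda^2\ge\tfrac14\|Y_\pf\|^2\ge\tfrac18(\|Y\|^2-1).
\]
Every partial derivative in $(\lambda,Y)$ is therefore bounded by a polynomial in $\|Y\|$ times $e^{-\|Y\|^2/32}$. Thus $\lambda\mapsto\Phi_\lambda$ is a smooth map from $[0,1]$ to the Schwartz space of $\gf$. The distributions $u_{ki}$ are tempered, so the functions $u_{ki}(\Phi_\lambda)$ are smooth on $[0,1]$. Their Taylor expansions at $0$, combined with \eqref{jordan}, give the result.
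\end{proof}

Theorem~\ref{thm-small} follows from \eqref{normalized}, Lemma~\ref{lem-local} and Proposition~\ref{prop-exp}.

\section{Proof of Theorem \ref{thm-large}}\label{sec-large}

Let $\Delta=\Delta_p(\tau)$ with $\tau\not\cong\tau_\theta$, and let $K\subset\K_0$ be neat. Write $k_t(x)$ for the function $k_G(x)$ attached to $h_t\otimes\one_K$, so that
\[
k_t(x)=\sum_{\gamma\in\Gamma_{x_f}}h_t(x_\infty^{-1}\gamma x_\infty).
\]
This equals $\tr e_t(z,z)$, where $e_t$ is the heat kernel of $\Delta$ on the complete manifold $\Gamma_{x_f}\bs\wX$ and $z$ is the image of $x_\infty$. By the semigroup property, $k_t(x)=\|e_{t/2}(\cdot,z)\|_{L^2}^2$, and $e_{t/2}(\cdot,z)=e^{-(t-1)\Delta/2}e_{1/2}(\cdot,z)$ for $t\ge1$. So Lemma~\ref{lem-gap} gives
\[
0\le k_t(x)\le e^{-c_\tau(t-1)}k_1(x),\qquad t\ge1 .
\]
Apply \eqref{key1} to $h_t$ and \eqref{key2} to $h_1$. Together with \eqref{crude} this yields
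\[
|J_K(h_t)|\ll e^{-c_\tau t}R^r+e^{b_mt-R/2},\qquad t\ge1,\ R\ge R_0,
\]
uniformly in $K$. Taking $R=R_0+2(b_m+c_\tau)t$, we obtain
\begin{equation}\label{decay}
|J_K(h_t)|\ll t^re^{-c_\tau t},\qquad t\ge1 .
\end{equation}
By \eqref{normalized}, this proves Theorem~\ref{thm-large} with any $0<c<c_\tau$.\qed

\section{Approximation of $L^2$-analytic torsion}\label{sec-approx}

Let $\{K_j\}$ be as in Theorem~\ref{thm-main}. We first consider a fixed test function.

\begin{lem}\label{lem-limit}
For every $h\in\cS(G_\infty)$ we have $J_{K_j}(h)\to h(1)$ as $j\to\infty$.
\end{lem}

\begin{proof}
Fix $R\ge R_0$. By \eqref{cond} and dominated convergence,
\[
\int W_R(x)\sum_{\gamma\in G(\Q)}(h\otimes\one_{K_j})(x^{-1}\gamma x)\,dx\longrightarrow h(1)\int W_R(x)\,dx,
\]
where the integrals are over $G(\Q)\bs G(\A)^1$. The majorant is provided by \eqref{key2} for $K=\K_0$. The estimate \eqref{key1} is uniform in $j$, so
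\[
\limsup_{j\to\infty}\Bigl|J_{K_j}(h)-\frac{h(1)}{v_G}\int W_R(x)\,dx\Bigr|\ll e^{-R/2}|h|_{1,m}.
\]
As $R\to\infty$, the integral of $W_R$ tends to $v_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $p$, and let $h_t$ belong to $\Delta_p(\tau)$. By Proposition~\ref{prop-exp},
\[
\Lambda(u)=\FP_{s=0}\Bigl(\frac1{s\Gamma(s)}\int_0^1u(\psi_t)\,t^{s-1}\,dt\Bigr)
\]
is a well defined linear form on $\cV_G$. The function $1/(s\Gamma(s))$ is entire and equals $1$ at $s=0$. By \eqref{normalized}, Lemma~\ref{lem-local} and \eqref{decay}, the zeta function of $X(K_j)$ therefore satisfies
\begin{equation}\label{split}
\begin{split}
\frac1{\vol(X(K_j))}\FP_{s=0}\frac{\zeta_p(s;\tau)}s=\Lambda(u_{K_j})&+\int_0^1\bigl(J_{K_j}(h_t)-u_{K_j}(\psi_t)\bigr)\frac{dt}t\\
&+\int_1^\infty J_{K_j}(h_t)\frac{dt}t .
\end{split}
\end{equation}
By Lemma~\ref{lem-limit}, $u_{K_j}\to\ev_0$ weakly. Every linear form on a finite dimensional space of distributions is evaluation at some test function. Hence $\Lambda(u_{K_j})\to\Lambda(\ev_0)$ by Proposition~\ref{prop-finite}.

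For each $t$, both $J_{K_j}(h_t)$ and $u_{K_j}(\psi_t)$ tend to $h_t(1)$. Lemma~\ref{lem-local} and \eqref{decay} give majorants, independent of $j$, for the two integrals in \eqref{split}. So \eqref{split} converges to
\[
\Lambda(\ev_0)+\int_1^\infty h_t(1)\frac{dt}t=\FP_{s=0}\Bigl(\frac1{s\Gamma(s)}\int_0^\infty h_t(1)\,t^{s-1}\,dt\Bigr).
\]
Here we used that $h_t(1)$, as the limit of $J_{K_j}(h_t)$, also satisfies the bound \eqref{decay}. Multiplying by $\frac12(-1)^pp$ and summing over $p$ gives \eqref{limit}.
\end{proof}

\subsection{Proof of Corollary \ref{cor-main}}
In both cases almost all $K_j$ lie in one open compact subgroup, and there is a prime $q$ such that the projections of the $K_j$ to $G(\Q_q)$ shrink to $1$. This implies \eqref{cond}. For large $j$ these projections consist of matrices congruent to $1$ modulo $q^2$. Their eigenvalues lie in the torsion free group $\{z\in\overline{\Q}_q:|z-1|_q\le q^{-2}\}$, so $K_j$ is neat. Theorem~\ref{thm-main} applies after finitely many terms are dropped.\qed

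\begin{thebibliography}{FLM15}

\bibitem[Ar78]{Ar78} J.~Arthur, \emph{A trace formula for reductive groups I. Terms associated to classes in $G(\Q)$}, Duke Math. J. \textbf{45} (1978), 911--952.

\bibitem[Ar81]{Ar81} J.~Arthur, \emph{The trace formula in invariant form}, Ann. of Math. (2) \textbf{114} (1981), 1--74.

\bibitem[Ar85]{Ar85} J.~Arthur, \emph{A measure on the unipotent variety}, Canad. J. Math. \textbf{37} (1985), 1237--1274.

\bibitem[Ar05]{Ar05} J.~Arthur, \emph{An introduction to the trace formula}, Clay Math. Proc. \textbf{4} (2005), 1--263.

\bibitem[BaV]{BaV} D.~Barbasch, D.~Vogan, \emph{The local structure of characters}, J. Funct. Anal. \textbf{37} (1980), 27--55.

\bibitem[BV]{BV} N.~Bergeron, A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013), 391--447.

\bibitem[Be25]{Be25} T.~Berland, \emph{Asymptotics of analytic torsion for congruence quotients of $\SL(n,\R)/\operatorname{SO}(n)$}, arXiv:2507.10339.

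\bibitem[Be26]{Be26} T.~Berland, \emph{Asymptotic behaviour of analytic torsion and cohomological torsion for $\Q$-rank $1$ arithmetic groups}, arXiv:2604.22711.

\bibitem[BGV]{BGV} N.~Berline, E.~Getzler, M.~Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem[BCZ]{BCZ} R.~Beuzart-Plessis, P.-H.~Chaudouard, M.~Zydor, \emph{The global Gan-Gross-Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES \textbf{135} (2022), 183--336.

\bibitem[Ch]{Ch} P.-H.~Chaudouard, \emph{On the fine expansion of the unipotent contribution of the Guo-Jacquet trace formula}, arXiv:1908.00961.

\bibitem[CoMc]{CoMc} D.~Collingwood, W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[Do]{Do} H.~Donnelly, \emph{Asymptotic expansions for the compact quotients of properly discontinuous group actions}, Illinois J. Math. \textbf{23} (1979), 485--496.

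\bibitem[FL16]{FL16} T.~Finis, E.~Lapid, \emph{On the continuity of the geometric side of the trace formula}, Acta Math. Vietnam. \textbf{41} (2016), 425--455.

\bibitem[FL18]{FL18} T.~Finis, E.~Lapid, \emph{An approximation principle for congruence subgroups II: application to the limit multiplicity problem}, Math. Z. \textbf{289} (2018), 1357--1380.

\bibitem[FLM15]{FLM15} T.~Finis, E.~Lapid, W.~M\"uller, \emph{Limit multiplicities for principal congruence subgroups of $\GL(n)$ and $\SL(n)$}, J. Inst. Math. Jussieu \textbf{14} (2015), 589--638.

\bibitem[GLMS]{GLMS} I.~Glazer, E.~Lapid, Z.~Mao, M.~Shusterman, \emph{Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.

\bibitem[Lo]{Lo} J.~Lott, \emph{Heat kernels on covering spaces and topological invariants}, J. Differential Geom. \textbf{35} (1992), 471--510.

\bibitem[Mat]{Mat} V.~Mathai, \emph{$L^2$-analytic torsion}, J. Funct. Anal. \textbf{107} (1992), 369--386.

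\bibitem[MaMu]{MaMu} Y.~Matsushima, S.~Murakami, \emph{On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. (2) \textbf{78} (1963), 365--416.

\bibitem[MM17]{MM17} J.~Matz, W.~M\"uller, \emph{Analytic torsion of arithmetic quotients of the symmetric space $\SL(n,\R)/\operatorname{SO}(n)$}, Geom. Funct. Anal. \textbf{27} (2017), 1378--1449.

\bibitem[MM20]{MM20} J.~Matz, W.~M\"uller, \emph{Approximation of $L^2$-analytic torsion for arithmetic quotients of the symmetric space $\SL(n,\R)/\operatorname{SO}(n)$}, J. Inst. Math. Jussieu \textbf{19} (2020), 307--350.

\bibitem[MM23]{MM23} J.~Matz, W.~M\"uller, \emph{Analytic torsion for arithmetic locally symmetric manifolds and approximation of $L^2$-torsion}, J. Funct. Anal. \textbf{284} (2023); arXiv:2002.04598, whose numbering is used here.

\bibitem[MW]{MW} C.~M{\oe}glin, J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

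\bibitem[Mu]{Mu} W.~M\"uller, \emph{The trace class conjecture in the theory of automorphic forms. II}, Geom. Funct. Anal. \textbf{8} (1998), 315--355.

\bibitem[MP]{MP} W.~M\"uller, J.~Pfaff, \emph{The analytic torsion and its asymptotic behaviour for sequences of hyperbolic manifolds of finite volume}, J. Funct. Anal. \textbf{267} (2014), 2731--2786.

\bibitem[Ra]{Ra} J.~Raimbault, \emph{Asymptotics of analytic torsion for hyperbolic three-manifolds}, Comment. Math. Helv. \textbf{94} (2019), 459--531.

\bibitem[RS]{RS} D.~B.~Ray, I.~M.~Singer, \emph{$R$-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. \textbf{7} (1971), 145--210.

\end{thebibliography}
\end{document}
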